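# Full large deviation principles for the largest eigenvalue of sub-Gaussian random tensors and spherical spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle for the maximum, over the unit sphere of $\mathbb R^N$, of a random polynomial of bounded degree with i.i.d. sub-Gaussian coefficients. This maximum is the largest eigenvalue of a symmetric random tensor when the polynomial is homogeneous, and the ground state energy of a mixed spherical spin glass in general. The only further assumption is that the log-Laplace transform of the coefficients, divided by $t^2$, has limits at $\pm\infty$. The rate function is given by a minimax formula, which couples a Parisi functional to a finite description of the localized part of the maximizer. It always agrees with the Gaussian rate function near the typical value, and it agrees everywhere if and only if the coefficients are sharp sub-Gaussian. Wherever the two differ, the maximizer localizes. The proof uses no spectral theory.

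## 1. Introduction

### 1.1. Background

The largest eigenvalue of a symmetric matrix is the maximum of a quadratic form on the sphere. The same maximum for polynomials of higher degree appears in tensor principal component analysis, in the study of entanglement, and in the theory of spin glasses.

Fix a nonzero polynomial $\xi(t)=\sum_{p=2}^P\gamma_p^2t^p$ with $\gamma_p\ge0$. Let $(X_\alpha)$ be i.i.d. variables indexed by multi-indices $\alpha\in\mathbb Z_{\ge0}^N$, with a law $\mu$ of mean zero and variance one. Set
$$H(u)=\frac1{\sqrt N}\sum_{2\le|\alpha|\le P}c_\alpha X_\alpha u^\alpha,\qquad c_\alpha=\gamma_{|\alpha|}\sqrt{\frac{|\alpha|!}{\alpha!}},\qquad L_N=\max_{|u|=1}H(u).\tag{1.1}$$
Then $\mathbb EH(u)H(u')=\xi(\langle u,u'\rangle)/N$. For $\xi=t^p$, $L_N$ is the largest eigenvalue of a symmetric $p$-tensor whose entries are independent up to symmetry. For $\xi=2t^2$ it is the largest eigenvalue of a Wigner matrix, normalized as in [11].

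*Laws of large numbers.* For Gaussian $\mu$, $L_N$ converges to a constant $E_0=E_0(\xi)>0$, computed by Chen and Sen [9] and by Jagannath and Tobasco [17]. Sawhney and Sellke [22] proved that the limit is universal under moment conditions. Non-asymptotic bounds for non-Gaussian tensors are given in [12].

*Large deviations for matrices.* The Gaussian case of degree two was solved in [5], and in [13] with an external field. Guionnet and Husson [15] introduced tilting by spherical integrals and showed that sharp sub-Gaussian laws have the Gaussian rate function. Other laws were treated on part of the line in [4]. Cook, Ducatez and Guionnet [11] obtained a full large deviation principle under three regularity assumptions on $\mu$. They found that deviations are produced by a mixture of localized and delocalized effects.

*Large deviations in higher degree.* Much less is known here, even for Gaussian coefficients. The Kac–Rice formula gives upper bounds [1]. Huang and Sellke [16] determined the upper tail for models with one step of replica symmetry breaking and no field. For general mixtures there is a replica prediction by Lacroix-A-Chez-Toine, Fyodorov and Le Doussal [19]. For Ising spins with Gaussian disorder, the upper tail was computed by Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat [7], following Talagrand [25]. As far as we know, no large deviation principle for $L_N$ was available for any non-Gaussian law in degree at least three.

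The methods for matrices do not extend. They rely on the fact that a spherical integral is asymptotically an explicit function of the top eigenvalue. For a mixed spin glass the free energy does not determine the ground state, and there is no resolvent with which to locate the maximum under a tilted law.

### 1.2. Our contributions

**Theorem** (informal; see Theorems 2.1 and 2.2). *For every $\xi$ and every sub-Gaussian $\mu$ satisfying a mild tail condition, $L_N$ satisfies a large deviation principle with speed $N$ and an explicit rate function $I^\mu$. Let $I^{\mathrm G}$ be the Gaussian rate function.*

- *$I^\mu\le I^{\mathrm G}$, with equality near $E_0$. There the maximizer stays delocalized.*
- *Equality holds everywhere if and only if $\mu$ is sharp sub-Gaussian.*
- *Wherever $I^\mu<I^{\mathrm G}$, the maximizer has a localized part.*

We also obtain the following.

- Theorem 2.4 computes the exponential moments of the Gaussian ground state for every $\xi$ and every deterministic external field, whatever the number of levels of replica symmetry breaking.
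- In degree two, Theorem 2.1 gives a new proof and a new formula for the principle of [11], under weaker assumptions.
- Corollary 2.3 shows that bounded entries can force the maximizer to have a coordinate of order one. The clique picture conjectured in [11, Section 3] for compactly supported laws therefore fails in general.

### 1.3. Innovations of the proof

We take from [11] the strategy of fixing the localized part of the maximizer before optimizing over a tilt. The following ingredients replace its spectral arguments.

1. **A reduction to a Gaussian spin glass.** Once the localized part is fixed, the law $\mu$ matters only through one scalar and one external field. All other coefficients can be made Gaussian, at the level of exponentially small probabilities.
2. **Exponential moments from typical values.** We bound the exponential moments of the ground state from below by the typical ground state of a larger model, in which blocks of spins carry weighted labels. The usual Parisi formula applies to that model.
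3. **Many scales at once.** For tensors, the localized coordinates can live on arbitrarily many interacting scales. A sampling argument followed by linear algebra shows that finitely many power laws suffice. This produces a rate function independent of $N$.

### 1.4. Structure of the paper

Section 2 states the results and Section 3 lists open questions. Sections 4 and 5 give the main idea and the notation. In Section 6 we state the technical results and deduce Theorems 2.1 and 2.2 and Corollary 2.3. Sections 7–10 and the Appendix contain the remaining proofs.

## 2. Main results

### 2.1. Model assumptions

Let $\Lambda(t)=\log\mathbb Ee^{tX}$ for $X\sim\mu$. Put $\psi(t)=\Lambda(t)/t^2$ and $\psi(0)=\frac12$. Throughout we assume that
$$\bar\psi:=\sup_t\psi(t)<\infty,\qquad\text{and the limits }\psi(+\infty),\ \psi(-\infty)\text{ exist.}\tag{2.1}$$
The two limits may differ. Thus $\psi$ is continuous and nonnegative on $[-\infty,\infty]$. Every compactly supported law satisfies (2.1), with $\psi(\pm\infty)=0$. The law $\mu$ is *sharp sub-Gaussian* if $\bar\psi=\frac12$. The Rademacher and uniform laws are examples.

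### 2.2. Minimax formula for the upper tail rate

A *profile* $\pi$ is a finite, possibly empty, list of triples $(m_k,z_k,a_k)$ with $m_k>0$, $z_k\neq0$ and $a_k\in[0,\frac12)$, whose total mass $q=\sum_km_k$ is less than $1$. It describes a sparse vector, as follows.

- If $a_k=0$, we require $m_k=z_k^2$ and call $k$ a *hub*. It stands for one coordinate equal to $z_k$.
- If $a_k>0$, we call $k$ a *block*. It stands for $\lfloor m_kz_k^{-2}N^{2a_k}\rfloor$ coordinates equal to $z_kN^{-a_k}$.

For a tuple $\mathbf k=(k_1,\dots,k_p)$, let $\nu(\mathbf k)$ be the product of the factorials of the multiplicities of the hubs in $\mathbf k$. Define
$$\tau_{\mathbf k}=\lim_{N\to\infty}\gamma_p\sqrt{p!/\nu(\mathbf k)}\;z_{k_1}\cdots z_{k_p}\,N^{\frac12-a_{k_1}-\dots-a_{k_p}}\in[-\infty,\infty],$$
$$f_\pi(\theta)=\theta^2\sum_{p}\gamma_p^2\sum_{k_1,\dots,k_p}m_{k_1}\cdots m_{k_p}\,\psi(\theta\tau_{\mathbf k}),\qquad\theta>0,\tag{2.2}$$
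with $f_\pi(0)=0$. Each summand is a nonnegative multiple of $\theta^2$ or of $\Lambda(\theta\tau_{\mathbf k})$. Hence $f_\pi$ is smooth, convex and nondecreasing.

For $w\in\ell^2$, set
$$Y_w=\sum_{1\le|\alpha|\le P-1}\gamma_{|\alpha|+1}\sqrt{\frac{(|\alpha|+1)!}{\alpha!}}\;w^\alpha X_\alpha .$$
This variable has variance $\xi'(|w|^2)$. If $h$ is the vector of hub values of $\pi$ and $g$ is an independent standard Gaussian, put
$$Y_\pi=Y_h+\sqrt{\xi'(q)-\xi'(|h|^2)}\;g.$$

Let $\mathcal K_q$ be the convex set of functions on $[q,1]$ of the form
$$\eta(t)=\eta(q)+\int_q^t\zeta(s)\xi''(s)\,ds,\qquad\eta(q)>0,$$
where $\zeta\ge1$ is a nondecreasing step function. Define
$$\mathcal J_\theta(\eta)=\frac12\int_q^1\Big(\frac{\xi''}{\eta}+\theta^2\eta\Big)dt,\qquad\Gamma_\pi(\theta)=\inf_{\eta\in\mathcal K_q}\Big\{\log\mathbb E\,e^{Y_\pi^2/(2\eta(q))}+\mathcal J_\theta(\eta)\Big\},\tag{2.3}$$
and
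$$\Psi_\pi=f_\pi+\Gamma_\pi,\qquad I_\pi(x)=\sup_{\theta\ge0}\{\theta x-\Psi_\pi(\theta)\}.$$
The rate function is
$$I^\mu(x)=\inf_\pi I_\pi(x)\quad(x\ge E_0),\qquad I^\mu(x)=+\infty\quad(x<E_0).\tag{2.4}$$
The empty profile gives a function $\Psi^{\mathrm G}(\theta)=\inf_{\mathcal K_0}\mathcal J_\theta$ that does not depend on $\mu$. We write $I^{\mathrm G}$ for the corresponding $I_\pi$, again set to $+\infty$ below $E_0$.

### 2.3. A full large deviation principle

**Theorem 2.1.** *Under (2.1), $L_N$ satisfies a large deviation principle with speed $N$ and good rate function $I^\mu$. On $[E_0,\infty)$ the function $I^\mu$ is locally Lipschitz and strictly increasing, and $I^\mu(E_0)=0$. In particular,*
$$\lim_{N\to\infty}\frac1N\log\mathbb P(L_N\ge x)=-I^\mu(x),\qquad x\ge E_0.$$

In degree three, for instance, a block with $a=\frac16$ describes a tilted clique on about $N^{1/3}$ indices. A hub together with a block with $a=\frac14$ describes a tilted clique in the link of one index.

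### 2.4. Universality and localization

Let $u^*$ be a maximizer of $H$. We measure localization by
$$\ell_R(u)=\sum_iu_i^2\,1\{|u_i|>R/\sqrt N\}.$$

**Theorem 2.2.** *Assume (2.1).*

(a) *$I^\mu\le I^{\mathrm G}$, and there is $x_\mu>E_0$ such that $I^\mu=I^{\mathrm G}$ on $[E_0,x_\mu]$.*

(b) *If $\mu$ is sharp sub-Gaussian, then $I^\mu=I^{\mathrm G}$. Otherwise $\limsup_{x\to\infty}I^\mu(x)/I^{\mathrm G}(x)<1$.*

(c) *Let $x>E_0$, and suppose that $x\le x_\mu$ or that $\mu$ is sharp sub-Gaussian. For all $\delta>0$ and $R_N\to\infty$, the probability $\mathbb P(\ell_{R_N}(u^*)\ge\delta\mid L_N\ge x)$ decays exponentially in $N$.*

(d) *If $I^\mu(x)<I^{\mathrm G}(x)$, there is $\delta>0$ such that $\mathbb P(\ell_R(u^*)\le\delta\mid L_N\ge x)$ decays exponentially for every fixed $R$.*

**Corollary 2.3.** *Fix $\xi$ and $x>E_0$, and let $\mu$ be the standardized Bernoulli$(\rho)$ law. If $\rho$ is small enough, there is $\delta>0$ such that $\mathbb P(\|u^*\|_\infty\le\delta\mid L_N\ge x)$ decays exponentially.*

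For matrices with bounded entries, [11] conjectured that the localized part of the eigenvector is spread over about $\sqrt N$ coordinates of size $N^{-1/4}$. Corollary 2.3 gives counterexamples. The mechanism is a vertex of high degree, as in the sparse regime studied in [3].

### 2.5. Exponential moments of the Gaussian ground state

For $q\in[0,1)$ put $\xi_q(r)=\xi(q+r)-\xi(q)-\xi'(q)r$.

**Theorem 2.4.** *Let $n/N\to1$, and let $G$ be a centered Gaussian field on $\{v\in\mathbb R^n:|v|^2=1-q\}$ with covariance $\xi_q(\langle v,v'\rangle)/N$. Let $B\in\mathbb R^n$ be deterministic with $|B|=b$. For every $\theta>0$, locally uniformly in $b$,*
$$\frac1N\log\mathbb E\exp\Big(\theta N\max_v\{G(v)+\langle B,v\rangle\}\Big)\longrightarrow\Gamma_q(\theta,b):=\inf_{\eta\in\mathcal K_q}\Big\{\frac{b^2}{2\eta(q)}+\mathcal J_\theta(\eta)\Big\}.$$

A formula of this type, written in the Crisanti–Sommers parametrization and with a Gaussian field, was predicted in [19]. Taking $q=b=0$ and using Jensen's inequality and Gaussian concentration gives
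$$\theta E_0\le\Psi^{\mathrm G}(\theta)\le\theta E_0+\tfrac12\xi(1)\theta^2.\tag{2.5}$$

## 3. Outlook and open questions

*Optimal profiles.* We do not solve the minimization in (2.4). In particular, we do not know whether the set where $I^\mu=I^{\mathrm G}$ is always an interval.

*Non-symmetric tensors.* The injective norm leads to a non-convex multi-species model. It would require a substitute for Theorem 2.4.

*Higher speeds.* Our results concern speed $N$ only. They do not give the lower tail at its own speed. They also do not address the large deviation principle for the empirical spectral measure of sign matrices, a problem discussed in [2].

## 4. Proof ideas

Let $w$ be a sparse vector with $|w|^2=q$, and let $v$ vanish on its support. Sorting monomials by their degree in $v$ gives
$$H(w+v)=H(w)+\langle B,v\rangle+\widetilde H(v).\tag{4.1}$$
The three terms involve disjoint sets of coefficients, so they are independent.

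The first term satisfies
$$f_N(\theta,w):=\frac1N\log\mathbb Ee^{\theta NH(w)}=\theta^2\sum_p\gamma_p^2\sum_{i_1,\dots,i_p}w_{i_1}^2\cdots w_{i_p}^2\,\psi\big(\theta\sqrt N\,c_{\alpha(\mathbf i)}w_{i_1}\cdots w_{i_p}\big),\tag{4.2}$$
where $\alpha(\mathbf i)$ records the multiplicities in $\mathbf i$. This is the origin of $f_\pi$.

In the second term, $B_j=Y_j/\sqrt N$, where the $Y_j$ are i.i.d. copies of $Y_w$.

The third term has covariance $\xi_q(\langle v,v'\rangle)/N$. When $v$ is delocalized, each coefficient has little influence on it, so it can be replaced by the Gaussian field $G$. By rotation invariance only $|B|$ then matters. Integrating Theorem 2.4 over $B$ gives $\Gamma_\pi$.

Finally, there are only $e^{o(N)}$ essentially different vectors $w$, and the least costly one determines the rate.

## 5. Notational conventions

Constants $C,c>0$ may depend on $\mu$ and $\xi$. Other dependence is indicated. We write $|\cdot|$ for the Euclidean norm, and $q$ for the mass of the profile under discussion.

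For $w$ with $|w|^2=q<1$, let $\mathsf D_w$ be the set of $v$ vanishing on the support of $w$ such that
$$|v|^2=1-q,\qquad\|v\|_\infty\le N^{-1/2}\log N.$$
Let $\mathsf D_w'\subset\mathsf D_w$ be a $1/N$-net with at most $(3N)^N$ points. We denote by $\mathcal L_K$ the event that $H$ is $K$-Lipschitz on the unit ball.

Since $\mathbb Ee^{tY_\pi}\le e^{\bar\psi\xi'(q)t^2}$, integrating $t$ against a Gaussian gives
$$\log\mathbb Ee^{sY_\pi^2}\le-\tfrac12\log\big(1-4s\bar\psi\,\xi'(q)\big),\qquad0\le4s\bar\psi\,\xi'(q)<1.\tag{5.1}$$

## 6. Proofs of the main results

The first two lemmas are proved in the Appendix.

**Lemma 6.1.** *For $K\ge C$ we have $\mathbb P(\mathcal L_K^c)\le e^{-cK^2N}$.*

**Lemma 6.2** (Replacement). *Fix $k\ge1$. Let $\mathcal T\subset(\mathsf D_w)^k$ be nonempty with at most $(3N)^{kN}$ points, let $\phi:\mathcal T\to\mathbb R$, and set*
$$\mathcal M=\max_{\mathbf v\in\mathcal T}\Big\{\phi(\mathbf v)+\frac1k\sum_{i\le k}\widetilde H(v^i)\Big\}.$$
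*Let $\mathcal M^{\mathrm G}$ be the same quantity with Gaussian coefficients. If $\chi\in C^3(\mathbb R)$ has bounded derivatives of orders one to three, then uniformly in $w,\mathcal T,\phi$,*
$$\log\mathbb Ee^{N\chi(\mathcal M)}=\log\mathbb Ee^{N\chi(\mathcal M^{\mathrm G})}+o(N).$$
*Consequently, if $F$ is a half-line, $F^\delta$ is its $\delta$-neighborhood and $A>0$, then*
$$\mathbb P(\mathcal M^{\mathrm G}\in F)\le e^{o(N)}\big(\mathbb P(\mathcal M\in F^\delta)+e^{-AN}\big),$$
*and the same holds with $\mathcal M$ and $\mathcal M^{\mathrm G}$ exchanged.*

**Proposition 6.3** (Upper bound). *Let $U_N$ be permutation-invariant subsets of the unit sphere. For all $x\in\mathbb R$ and $T>0$,*
$$\limsup_{N\to\infty}\frac1N\log\mathbb P\Big(\sup_{U_N}H\ge x\Big)\le-\inf_\pi\sup_{0\le\theta\le T}\{\theta x-\Psi_\pi(\theta)\}.$$
*The infimum may be restricted to profiles*

(i) *with $q\ge\delta/2$, if $\ell_{R_N}\ge\delta$ on $U_N$ for some $R_N\to\infty$;*

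(ii) *with $q\le\delta$, if $\ell_R\le\delta$ on $U_N$ for some fixed $R$;*

(iii) *without hubs, if $\sup_{u\in U_N}\|u\|_\infty\to0$.*

**Proposition 6.4** (Lower bound). *For every profile $\pi$, the function $\Psi_\pi$ is convex, and for all $x$,*
$$\liminf_{N\to\infty}\frac1N\log\mathbb P(L_N>x)\ge-I_\pi(x).$$

Propositions 6.3 and 6.4 are proved in Sections 7 and 8. The next two lemmas are proved in Section 10. Write $J(x)=\inf_\pi I_\pi(x)$ for all real $x$.

**Lemma 6.5** (Regularity). (a) *For all $\pi$ and $\theta\ge0$,*
$$\max\Big\{\theta\sqrt{(1-q)\xi'(q)},\ \tfrac12\theta^2\xi(1-q)\Big\}\le\Gamma_\pi(\theta)\le C\big(\theta\sqrt{1-q}+\theta^2(1-q)\big).$$

(b) *$J$ is locally Lipschitz and vanishes on $(-\infty,E_0]$, and $J(x)/x$ is nondecreasing on $(0,\infty)$.*

(c) *For every $x$ there is $T$ such that $\inf_\pi\sup_{\theta\le T}\{\theta x-\Psi_\pi(\theta)\}=J(x)$.*

**Lemma 6.6** (Comparison). *For every $T$ there is $c_T>0$ such that the following hold for all $\pi$ and $0<\theta\le T$.*

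(a) *If $\theta q\le c_T$ or $\bar\psi=\frac12$, then $\Psi_\pi(\theta)\le\Psi^{\mathrm G}(\theta)-c_T\theta q$.*

(b) *If $\pi$ has no hubs, then $\Psi_\pi(\theta)\le\Psi^{\mathrm G}(\theta)+(\bar\psi-\frac12)\xi(1)\theta^2$.*

For $x>E_0$, let $\theta_x$ maximize $\theta x-\Psi^{\mathrm G}(\theta)$. By (2.5), $\theta_x>0$ and
$$I^{\mathrm G}(x)\ge\frac{(x-E_0)^2}{2\xi(1)}.\tag{6.1}$$
By Lemma 6.5(a), $\theta_x$ is locally bounded. If $T\ge\theta_x$, then every profile satisfies
$$\sup_{\theta\le T}\{\theta x-\Psi_\pi(\theta)\}\ge\min\big\{I^{\mathrm G}(x)+c_T\theta_xq,\ c_T^2\big\}.\tag{6.2}$$
Indeed, when $\theta_xq\le c_T$ we apply Lemma 6.6(a) at $\theta_x$. Otherwise we apply it at $\theta=c_T/q<\theta_x$, where $\theta x-\Psi^{\mathrm G}(\theta)\ge0$ by concavity. If $\bar\psi=\frac12$, the first argument always applies, and $c_T^2$ may be omitted from (6.2).

### 6.1. Proof of Theorem 2.1

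Propositions 6.3 and 6.4 and Lemma 6.5(c) give
$$\frac1N\log\mathbb P(L_N\ge x)\to-J(x)\qquad\text{for all }x.$$
By (6.1) and (6.2), $J>0$ on $(E_0,\infty)$. By Lemma 6.5(b), $J$ is therefore continuous, strictly increasing and unbounded on $[E_0,\infty)$. The large deviation principle follows once we show that
$$\frac1N\log\mathbb P(L_N\le E_0-4\varepsilon)\to-\infty\qquad\text{for every }\varepsilon>0.\tag{6.3}$$

We follow the multi-replica concentration argument of [23, 16]. Huang and Sellke [16, Corollary 1.7 and the remark after it] proved the following for Gaussian coefficients and $\xi'(0)=0$. For all $k,\delta,\varepsilon$, with probability tending to one, there are unit vectors $u^1,\dots,u^k$ with $|\langle u^i,u^j\rangle|\le\delta$ for $i\ne j$ and $H(u^i)\ge E_0-\varepsilon$ for all $i$.

By rotation invariance we may take each $u^i$ to be uniformly distributed. They then lie in $\mathsf D_0$ with high probability. Let $\mathcal T$ consist of the $k$-tuples from $\mathsf D_0'$ whose pairwise inner products are at most $2\delta$ in absolute value. Take $w=0$ and $\phi=0$ in Lemma 6.2. By Lemma 6.1, the median of $\mathcal M^{\mathrm G}$ is at least $E_0-2\varepsilon$ for large $N$.

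Each average $\frac1k\sum_iH(v^i)$ with $\mathbf v\in\mathcal T$ has variance at most $s/N$, where $s=\xi(1)/k+\xi(2\delta)$. Gaussian concentration gives
$$\mathbb P(\mathcal M^{\mathrm G}\le E_0-3\varepsilon)\le e^{-\varepsilon^2N/(2s)}.$$
Since $L_N\ge\mathcal M$ and $s$ can be made arbitrarily small, Lemma 6.2 yields (6.3). ∎

### 6.2. Proof of Theorem 2.2

The empty profile gives $I^\mu\le I^{\mathrm G}$. Choose $T$ that bounds $\theta_x$ on $(E_0,E_0+1]$, and then $x_\mu\in(E_0,E_0+1]$ with $I^{\mathrm G}(x_\mu)<c_T^2$. Now (6.2) gives (a) and the first claim of (b). Together with Proposition 6.3(i), it also gives (c).

For (d), take $T=\theta_x$ and $\delta=c_T/T$. By Proposition 6.3(ii) and Lemma 6.6(a), the event $\{L_N\ge x,\ \ell_R(u^*)\le\delta\}$ has probability at most $e^{-NI^{\mathrm G}(x)+o(N)}$. This is exponentially smaller than $\mathbb P(L_N\ge x)$.

It remains to treat $\bar\psi>\frac12$ in (b). By convex duality there are $y\ne0$ and $\delta_0>0$ such that the Legendre transform of $\Lambda$ satisfies $\Lambda^*(y)=(1-\delta_0)y^2/2$. Let $p_0$ be the lowest degree in $\xi$. Take two blocks with masses $m$ and $1-m-m^2$, and with exponents
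$$a_1=\frac1{4p_0},\qquad a_2=\frac{\frac12-a_1}{p_0-1}.$$
The tuples in (2.2) fall into three classes.

- Tuples of length $p_0$ with exactly one index in the first block have total weight $\varepsilon\asymp m$. They share a common value $\tau_{\mathbf k}=\tau$, which can be made any nonzero number by the choice of $z_1$.
- All other tuples with at most one index in the first block have $\tau_{\mathbf k}=0$.
- The remaining tuples have total weight $O(m^2)$.

Put $\theta_0=x/\xi(1)$ and $\tau=y/\theta_0$. Using $\Lambda(\tau\theta)\ge\tau\theta y-\Lambda^*(y)$, we get
$$\Psi_\pi(\theta)\ge f_\pi(\theta)\ge\tfrac12\big(\xi(1)-\varepsilon-O(m^2)\big)\theta^2+\varepsilon\theta_0\theta-\tfrac12\varepsilon(1-\delta_0)\theta_0^2.$$
Optimizing in $\theta$ gives
$$I_\pi(x)\le\tfrac12\theta_0^2\big(\xi(1)-\varepsilon\delta_0+O(m^2)\big).$$
For small $m$ this is at most $(1-c)x^2/(2\xi(1))$, with $c>0$ independent of $x$. Comparison with (6.1) finishes the proof. ∎

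### 6.3. Proof of Corollary 2.3

Let $\pi$ be a single hub of mass $\frac12$. Then $Y_\pi$ is $\sigma X$ plus an independent centered variable, for some $\sigma>0$ depending only on $\xi$.

Put $b=\max(1,4x^2/\sigma^2)$ and assume $b\rho<\frac12$. Changing the Bernoulli parameter from $\rho$ to $b\rho$ has relative entropy at most $\rho b\log b$, and it makes the mean of $X^2$ at least $b/2$. Jensen's inequality and the Gibbs variational principle therefore give
$$\log\mathbb Ee^{sY_\pi^2}\ge\tfrac12s\sigma^2b-\rho b\log b,\qquad s\ge0.$$
Since $\mathcal J_\theta(\eta)\ge\theta^2\eta(q)/4$, we obtain $\Gamma_\pi(\theta)\ge\theta x-\rho b\log b$. Hence $I^\mu(x)\le\rho b\log b$.

On the other hand, for any $\delta_N\to0$, Proposition 6.3(iii), Lemma 6.6(b) and (2.5) give
$$\limsup_{N\to\infty}\frac1N\log\mathbb P\big(L_N\ge x,\ \|u^*\|_\infty\le\delta_N\big)\le-\frac{(x-E_0)^2}{4\bar\psi\,\xi(1)}.$$
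The Kearns–Saul inequality [18] states that
$$\bar\psi\le\frac{1-2\rho}{4\rho(1-\rho)\log\frac{1-\rho}\rho}.$$
So $\rho\bar\psi\to0$ as $\rho\to0$, and for small $\rho$ the exponent above is strictly less than $-I^\mu(x)$. As this holds for every sequence $\delta_N\to0$, a diagonal argument gives the claim for some fixed $\delta>0$. ∎

## 7. Large deviation upper bound

We prove Proposition 6.3. Fix $K$ large and $\varepsilon\in(0,\frac1{10})$. In this section constants may depend on $K$ and $T$. It suffices to find a profile $\pi$, obeying the relevant restriction, such that for all $\theta\in(0,T]$,
$$\limsup_{N\to\infty}\frac1N\log\mathbb P\Big(\sup_{U_N}H\ge x,\ \mathcal L_K\Big)\le-\theta x+\Psi_\pi(\theta)+C\sqrt\varepsilon.\tag{7.1}$$
We then let $\varepsilon\to0$, and afterwards $K\to\infty$ using Lemma 6.1. We work along a subsequence that attains the limit superior, and we pass to further subsequences freely.

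**Step 1: fixing the shape.** Let $\delta_N=1/\log N$. Round the coordinates of a unit vector toward zero, onto the grid
$$\{0\}\cup\{\pm\delta_NN^{-1/2}(1+\delta_N)^j:j\ge0\}.$$
This moves the vector by at most $2\delta_N$. The grid has $O(\log^2N)$ points in $[-1,1]$, so the rounded vector has $e^{o(N)}$ possible histograms. By a union bound there is a deterministic $u_N\in U_N$ such that the probability in (7.1) is at most
$$e^{o(N)}\,\mathbb P\Big(\max_\varrho H(\varrho u_N)\ge x-o(1),\ \mathcal L_K\Big),\tag{7.2}$$
where $\varrho$ ranges over permutations of the coordinates.

**Step 2: splitting the vector.** We may assume that $\ell_R(u_N)\to q(R)$ for every integer $R$. Let $q_*=\lim_{R\to\infty}q(R)$, and choose $R_N'\to\infty$ so slowly that $\ell_{R_N'}(u_N)\to q_*$.

Let $w=w_N$ be the restriction of $u_N$ to its coordinates larger than $R_N'/\sqrt N$ in absolute value, rescaled so that
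$$|w|^2=q:=(1-\varepsilon)q_*.$$
If $q_*=0$, take $w=0$. The support of $w$ has size $s\le N/R_N'^2$. The restrictions (i) and (ii) hold for this $q$.

Fix $R\ge1$ with $q(R)\le q_*+\varepsilon$, and let $v^0$ be the restriction of $u_N$ to its coordinates of size at most $R/\sqrt N$. For large $N$, the deficit $1-q-|v^0|^2$ lies in $[0,3\varepsilon]$. Distribute this deficit equally among the squares of the coordinates outside the support of $w$, keeping the signs. This produces a vector $v\in\mathsf D_w$ with
$$\|v\|_\infty\le2R/\sqrt N,\qquad|u_N-w-v|\le C\sqrt\varepsilon.$$

For a given support, the permutations of $w$ have a $1/R_N'$-net of size at most $(3R_N')^s$, made of permutations of $w$ with that support. Moreover $\binom Ns(3R_N')^s=e^{o(N)}$. The law of $H$ is permutation invariant, so (7.2) is at most
$$e^{o(N)}\,\mathbb P\Big(\max_{v\in V}H(w+v)\ge x-C\sqrt\varepsilon,\ \mathcal L_K\Big).\tag{7.3}$$
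Here $V$ is a $1/N$-net, of size at most $(3N)^N$, in $\{v\in\mathsf D_w:\|v\|_\infty\le2R/\sqrt N\}$.

**Step 3: exponential moments.** Use the decomposition (4.1). Let $\bar Y_j$ be $Y_j$ clipped to $[-M,M]$, and put $\bar B=\bar Y/\sqrt N$. On $\mathcal L_K$ we have $|B|\le K$. Hence for $v\in V$,
$$|\langle B-\bar B,v\rangle|\le\frac{2R}N\sum_j|Y_j|1\{|Y_j|>M\}\le\frac{2RK^2}M\le\varepsilon,$$
if $M$ is fixed large enough. We may therefore replace $B$ by $\bar B$ in (7.3), drop $\mathcal L_K$, and apply Markov's inequality.

Conditionally on $\bar B$, Lemma 6.2 with $\chi(t)=\theta t$ replaces $\widetilde H$ by $G$. We then enlarge $V$ to the whole sphere and apply Theorem 2.4, which is uniform over $|\bar B|\le M$. For every $\eta\in\mathcal K_q$ this gives
$$\mathbb E\Big[e^{\theta N\max_V(\langle\bar B,v\rangle+\widetilde H(v))}\,\Big|\,\bar B\Big]\le\exp\Big(\sum_j\frac{\bar Y_j^2}{2\eta(q)}+N\mathcal J_\theta(\eta)+o(N)\Big).$$
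So the left side of (7.1) is at most
$$-\theta x+C\sqrt\varepsilon+\mathcal J_\theta(\eta)+\limsup_{N\to\infty}\Big\{f_N(\theta,w)+\log\mathbb Ee^{\bar Y_w^2/(2\eta(q))}\Big\}.\tag{7.4}$$
If $q=0$, this proves (7.1) with the empty profile. From now on assume $q>0$.

**Step 4: the hubs.** Order the coordinates of $w_N$ by decreasing absolute value. We may assume that they converge coordinatewise to some $h\in\ell^2$. In case (iii), $h=0$.

In $Y_{w_N}$, every coefficient involving an index larger than $d$ is $O(d^{-1/2})$, uniformly in $N$. The Lindeberg central limit theorem therefore shows that $Y_{w_N}$ converges in law to
$$Y_\infty=Y_h+\sqrt{\xi'(q)-\xi'(|h|^2)}\;g.$$
Let $h^{(d)}$ consist of the nonzero entries among the first $d$ entries of $h$. If $\pi$ has mass $q$ and hubs $h^{(d)}$, then the law of $Y_\pi$ does not depend on the blocks, and it converges to that of $Y_\infty$ as $d\to\infty$.

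Suppose that $\eta$ comes within $\varepsilon$ of the infimum defining $\Gamma_\pi(\theta)$. Jensen's inequality and Lemma 6.5(a) then give $1/\eta(q)\le C/\xi'(q)$. On this range the functions $y\mapsto e^{\bar y^2/(2\eta(q))}$ are uniformly bounded and equicontinuous. So we can fix $d$ such that $|h|^2-|h^{(d)}|^2\le\varepsilon$ and, for all such $\pi$, $\theta$ and $\eta$,
$$\lim_{N\to\infty}\log\mathbb Ee^{\bar Y_{w_N}^2/(2\eta(q))}\le\log\mathbb Ee^{Y_\pi^2/(2\eta(q))}+\varepsilon.\tag{7.5}$$

**Step 5: the blocks.** It remains to choose the blocks so that
$$\limsup_{N\to\infty}f_N(\theta,w_N)\le f_\pi(\theta)+C\varepsilon\qquad\text{for all }\theta\le T.\tag{7.6}$$

Choose $d_N\to\infty$ so slowly that the first $d_N$ coordinates of $w_N$ have mass tending to $|h|^2$. Since $\psi$ is bounded, deleting from (4.2) the non-hub indices up to $d_N$ changes it by at most $C\varepsilon+o(1)$. The coordinates beyond $d_N$, which we call *small*, tend to zero uniformly and have total mass $m+o(1)$, where $m=q-|h|^2$. Tuples with a repeated small index have total weight $o(1)$. We may therefore compute $c_{\alpha(\mathbf i)}$ as if all small indices were distinct.

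Suppose $m>0$. What remains of (4.2) is a polynomial of degree at most $P$, with bounded kernels, in the measure $\sum_{i>d_N}w_i^2\delta_{w_i}$. Sample $n$ independent points from the normalization of this measure, and give each the mass $m/n$. For fixed $\theta$, the resulting polynomial differs from the original one by $O(n^{-1/2})+o(1)$ in $L^2$. The kernels $\theta\mapsto\theta^2\psi(\theta\tau)$ are convex and uniformly bounded on $[0,T+1]$, and they are nondecreasing. They are therefore uniformly Lipschitz on $[0,T]$.

So for some $n$ independent of $N$, there are small coordinates $y_N^1,\dots,y_N^n$ for which the error is at most $\varepsilon$ on all of $[0,T]$. They satisfy
$$|y_N^k|\to0,\qquad\sqrt N\,|y_N^k|\to\infty.$$
We may assume that their signs do not depend on $N$.

Put $\mathbf s_N=(\log N,\log|y_N^1|,\dots,\log|y_N^n|)$. Consider the finitely many linear forms $\lambda_j$ in $\mathbf s_N$ that give
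$$\log|y_N^k|\qquad\text{and}\qquad\log\big(\sqrt N\,|y_N^{k_1}\cdots y_N^{k_r}|\big),\quad0\le r\le P.$$
We may assume that $\lambda_j(\mathbf s_N)\to l_j\in[-\infty,\infty]$ for all $j$. Let $E$ be the common kernel of the forms with finite limits, and write $\mathbf s_N=\mathbf s_N'+\mathbf s_N''$ with $\mathbf s_N'\in E$ and $\mathbf s_N''\perp E$.

The forms with finite limits span $E^\perp$, so $\mathbf s_N''$ converges to some $\mathbf s''$. Consequently $\lambda_j(\mathbf s_N')\to l_j$ whenever $l_j$ is infinite. For $N_0$ large, the vector $\mathbf e=\mathbf s'_{N_0}$ thus has the following property: $\lambda_j(\mathbf e)$ vanishes if $l_j$ is finite, and has the sign of $l_j$ otherwise. Hence
$$\lambda_j(\mathbf s''+t\mathbf e)\to l_j\qquad\text{as }t\to\infty,\text{ for every }j.$$

The form with $r=0$ shows that the first coordinate of $\mathbf e$ is positive. Rescale $\mathbf e$ to $(1,-a_1,\dots,-a_n)$, and translate $\mathbf s''$ along $\mathbf e$ to $(0,\log|z_1|,\dots,\log|z_n|)$. Give $z_k$ the sign of $y_N^k$. The limits of $|y_N^k|$ and $\sqrt N|y_N^k|$ force $0<a_k<\frac12$.

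The numbers $z_kN^{-a_k}$ now give the same limiting arguments of $\psi$ as the numbers $y_N^k$. Since $\psi$ is continuous on $[-\infty,\infty]$, the hubs $h^{(d)}$ and the blocks $(m/n,z_k,a_k)$ satisfy (7.6). If $m=0$, the hubs alone do. Finally, if $h^{(d)}\ne h$, add an arbitrary block of mass $|h|^2-|h^{(d)}|^2$. This restores the total mass $q$ and does not decrease $f_\pi$.

Inserting (7.5) and (7.6) into (7.4) proves (7.1). ∎

## 8. Large deviation lower bound

We prove Proposition 6.4. Let $w=w_N$ be the vector described by $\pi$, rescaled by $1+o(1)$ so that $|w|^2=q$. Its support has size $o(N)$. By (4.2), $f_N(\theta,w)\to f_\pi(\theta)$. As in Step 4 above, $Y_w$ converges in law to $Y_\pi$.

Fix a large $M$ that is not an atom of $|Y_\pi|$, and condition on the event
$$\mathcal B_M=\{|Y_j|\le M\text{ for all }j\}.$$
Its exponential cost is
$$\lim_{N\to\infty}\frac1N\log\mathbb P(\mathcal B_M)=\log\mathbb P(|Y_\pi|\le M),\tag{8.1}$$
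which tends to $0$ as $M\to\infty$.

**Step 1: the Gaussian surrogate.** With $G$ as in Theorem 2.4, independent of everything else, let
$$\widetilde L=H(w)+\max_{|v|^2=1-q}\{\langle B,v\rangle+G(v)\}.$$
Set $\Xi_M(s)=\log\mathbb E[e^{sY_\pi^2}\mid|Y_\pi|\le M]$. Given $\mathcal B_M$, the Gärtner–Ellis theorem shows that $|B|^2\in[0,M^2]$ satisfies a large deviation principle with rate function $\Xi_M^*$. Theorem 2.4 and Varadhan's lemma then give
$$\frac1N\log\mathbb E[e^{\theta N\widetilde L}\mid\mathcal B_M]\longrightarrow f_\pi(\theta)+\Gamma^M(\theta),$$
where
$$\Gamma^M(\theta)=\sup_{r\in[0,M^2]}\ \inf_{\eta\in\mathcal K_q}\Big\{\frac r{2\eta(q)}-\Xi_M^*(r)+\mathcal J_\theta(\eta)\Big\}=\inf_{\eta\in\mathcal K_q}\Big\{\Xi_M\Big(\frac1{2\eta(q)}\Big)+\mathcal J_\theta(\eta)\Big\}.$$
The second equality is the minimax theorem. The expression is convex in $\eta$, and it is concave and upper semicontinuous in $r$, which ranges over a compact interval.

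As a limit of log-Laplace transforms, $\Gamma^M$ is convex in $\theta$. As an infimum of affine functions of $\theta^2$, it is concave in $\theta^2$. Its left and right derivatives must therefore agree on $(0,\infty)$. Also $\Gamma^M(\theta)\ge\frac12\theta^2\xi(1-q)$, by the argument for Lemma 6.5(a). The usual exponential tilting now gives, for every $x$,
$$\liminf_{N\to\infty}\frac1N\log\mathbb P(\widetilde L>x\mid\mathcal B_M)\ge-I^M(x),\qquad I^M(x):=\sup_{\theta\ge0}\{\theta x-f_\pi(\theta)-\Gamma^M(\theta)\}.\tag{8.2}$$

**Step 2: removing the truncation.** We claim that $\Gamma^M\uparrow\Gamma_\pi$. This is trivial if $q=0$, so assume $q>0$ and $\theta>0$. For $s\ge0$, the function $\Xi_M(s)$ increases in both $s$ and $M$, and it converges to $\Xi(s)=\log\mathbb Ee^{sY_\pi^2}$.

Let $\eta_M$ be asymptotically optimal for $\Gamma^M(\theta)$, and put $s_M=1/(2\eta_M(q))$. We have
$$\Xi_M(s)\ge\tfrac12s\,\xi'(q)\ \text{ for large }M,\qquad\mathcal J_\theta(\eta)\ge\tfrac12\theta^2(1-q)\eta(q).$$
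So along a subsequence $s_M\to s\in(0,\infty)$. For every $s'<s$, monotonicity gives $\Xi(s')\le\liminf\Xi_M(s_M)$. Using $\eta_M+\delta$ as a trial function in (2.3), we obtain
$$\Gamma_\pi(\theta)\le\lim_M\Gamma^M(\theta)+\tfrac12\theta^2\delta$$
for every $\delta>0$. This proves the claim.

In particular, $\Psi_\pi$ is convex. The convergence is locally uniform by Dini's theorem. With the common quadratic lower bound, this gives $I^M(x)\to I_\pi(x)$.

**Step 3: returning to $H$.** Condition on $H(w)$ and $B$, and note that $\|B\|_\infty\le M/\sqrt N$.

Suppose first that $|B|\ge(\log N)^{-1/2}$. Compose $G$ with an independent Haar rotation fixing $B$. This preserves the law of $G$ and the value of $\widetilde L$, and it makes the component of the maximizer orthogonal to $B$ uniformly distributed in direction. With conditional probability at least $\frac12$, the maximizer then has sup-norm at most $(M+C)\sqrt{\log N/N}$, so it lies in $\mathsf D_w$.

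If $|B|<(\log N)^{-1/2}$, use an unrestricted Haar rotation instead. This changes the value attained by at most $2|B|=o(1)$.

Lemma 6.1 for Gaussian coefficients shows that $G$ is $2K$-Lipschitz outside an event of probability $e^{-cK^2N}$. So we may also pass from $\mathsf D_w$ to $\mathsf D_w'$ at a cost $o(1)$. Lemma 6.2, with $\phi(v)=H(w)+\langle B,v\rangle$, then replaces $G$ by $\widetilde H$.

Since $L_N\ge\max_{\mathsf D'_w}H(w+v)$, it follows from (8.1) and (8.2) that for every $\delta>0$,
$$\liminf_{N\to\infty}\frac1N\log\mathbb P(L_N>x-\delta)\ge-I^M(x)+\log\mathbb P(|Y_\pi|\le M).$$
Let $M\to\infty$. The function $I_\pi$ is finite and convex, hence continuous, and the proposition follows. ∎

## 9. Exponential moments of the Gaussian ground state

We prove Theorem 2.4. The substitutions
$$\tilde\xi(s)=\xi_q((1-q)s),\qquad\tilde b=b\sqrt{1-q},\qquad\tilde\eta(s)=(1-q)\,\eta(q+(1-q)s)$$
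reduce it to $q=0$. The finite-$N$ quantity is convex in $\theta$ and $\theta$-Lipschitz in $b$, so convergence is automatically locally uniform. It is therefore enough to treat $n=N$ and fixed $(\theta,b)$. In this section constants may depend on $\theta$ and $b$.

Let $\mathcal H(\sigma)=NG(\sigma/\sqrt N)$, and write $y_0=(b,\dots,b)$ in any dimension. Set
$$W_N=\max_{|\sigma|^2=N}\{\mathcal H(\sigma)+\langle y_0,\sigma\rangle\}.$$
For a nondecreasing step function $\zeta\ge0$ on $[0,1]$, put $D(t)=\int_t^1\zeta\xi''$ and
$$\mathcal P(\zeta)=\inf_{\lambda>D(0)}\frac12\Big\{\frac{b^2}{\lambda-D(0)}+\int_0^1\frac{\xi''}{\lambda-D}\,dt+\lambda\Big\},\qquad\mathcal R(\zeta)=\frac12\int_0^1t\,\xi''\zeta\,dt.$$
The substitution $\theta\eta=\lambda-D$ shows that our goal is
$$\lim_{N\to\infty}\frac1{\theta N}\log\mathbb Ee^{\theta W_N}=\inf_{\zeta\ge\theta}\{\mathcal P(\zeta)-\mathcal R(\zeta)\}.\tag{9.1}$$

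Suppose $\zeta=\zeta_j$ on $[t_j,t_{j+1})$, where $0=t_0<\dots<t_r=1$. For a function $F$ on a Euclidean space, define $F_r=F$ and
$$F_j(y)=\frac1{\zeta_j}\log\mathbb E\exp\Big(\zeta_jF_{j+1}\big(y+\sqrt{\xi'(t_{j+1})-\xi'(t_j)}\,g\big)\Big),\qquad\mathsf S_\zeta F=F_0.$$
Here $g$ is a standard Gaussian vector, and $\zeta_j=0$ means a plain expectation. Each step is monotone and preserves Lipschitz constants.

We use two known results.

**Positivity principle** (Talagrand, in the form of Panchenko [20, Theorem 1]). *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. On the sphere of any dimension there is a random field $\mathsf p$, conditionally a centered Gaussian field of variance at most $C_\varepsilon$, such that for every probability measure $\nu$, two independent samples from the measure proportional to $e^{\mathsf p}\nu$ have normalized inner product below $-\varepsilon$ with averaged probability at most $\varepsilon$.*

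**Parisi formula for vector spins** (Chen and Mourrat [8, Theorem 1.1], extending [14, 21]). *Let $\nu$ be a finite measure with finite support spanning $\mathbb R^k$ and contained in its unit sphere. Let $\mathcal H_n$ be a centered Gaussian field on $(\mathbb R^k)^n$ with covariance $n\xi(\frac1n\sum_i\langle s_i,s_i'\rangle)$. With $F_\nu(y)=\log\int e^{\langle y,s\rangle}d\nu(s)$,*
$$\lim_{n\to\infty}\frac1n\mathbb E\log\int e^{\mathcal H_n}d\nu^{\otimes n}=\inf_{0\le\zeta\le1}\{\mathsf S_\zeta F_\nu(0)-\mathcal R(\zeta)\}.\tag{9.2}$$
This is the case of the covariance function $A\mapsto\xi(\operatorname{tr}A)$ in [8]. That function is convex on positive semidefinite matrices, and its gradient is a multiple of the identity, so the formula involves only scalar paths. The self-overlap correction in [8] is a constant here.

### 9.1. The one-body problem

**Lemma 9.1.** *Let $F(y)=\sqrt d\,|y|$ on $\mathbb R^d$. If $\beta\ge1$, $\theta\le\zeta\le\beta$ and $0\le\delta\le1$, then*
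$$\frac1d\mathsf S_\zeta F(y_0)\le\mathcal P(\zeta),\qquad\frac1d\mathsf S_\zeta[(1-\delta)F](y_0)\ge\mathcal P(\zeta)-C\beta\Big(\delta+\frac1d\Big).$$

*Proof.* We have $F\le F^\lambda:=|y|^2/(2\lambda)+d\lambda/2$. Gaussian integration shows that $\frac1d\mathsf S_\zeta F^\lambda(y_0)$ is the expression minimized in $\mathcal P(\zeta)$. This proves the first bound.

That expression diverges at both ends of $(D(0),\infty)$, so it has an interior minimizer $\lambda$. It satisfies $\lambda\le2\mathcal P(\zeta)\le C\beta$. Tilt the $j$th Gaussian increment by the density $\exp(\zeta_j(F^\lambda_{j+1}-F^\lambda_j))$, and let $Y$ be the endpoint of the resulting chain started at $y_0$. The coordinates of $Y$ are i.i.d. Gaussian variables.

Stationarity in $\lambda$ reads $\mathbb E\,\partial_\lambda F^\lambda(Y)=0$, that is, $\mathbb E|Y|^2=d\lambda^2$. Hence $\operatorname{Var}|Y|^2\le2d\lambda^4$, and
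$$\mathbb E(F^\lambda-F)(Y)=\frac{\mathbb E(|Y|-\lambda\sqrt d)^2}{2\lambda}\le\frac{\operatorname{Var}|Y|^2}{2d\lambda^3}\le\lambda,\qquad\mathbb EF(Y)\le d\lambda.$$
Jensen's inequality at each step of the recursion gives
$$\mathsf S_\zeta[(1-\delta)F](y_0)\ge\mathsf S_\zeta F^\lambda(y_0)+\mathbb E[(1-\delta)F-F^\lambda](Y),$$
and the second bound follows. ∎

### 9.2. The upper bound in (9.1)

We use Guerra's interpolation [14], with independent copies of the Hamiltonian at the first level of the cascade, as in [10, 7].

By continuity we may assume $\theta<\zeta_0<\dots<\zeta_{r-1}$. Fix $\delta>0$ and $\beta>\max(1,\zeta_{r-1})$. Let $\Sigma$ be a $\delta\sqrt N$-net of the sphere $|\sigma|^2=N$ with at most $(3/\delta)^N$ points, and let $W_\Sigma$ be the maximum over $\Sigma$. By Lemma 6.1, replacing $W_N$ with $W_\Sigma$ changes the left side of (9.1) by $O(\delta)$.

Let $(v_\omega)_{\omega\in\mathbb N^{r+1}}$ be a Ruelle cascade with parameters $\theta/\beta<\zeta_0/\beta<\dots<\zeta_{r-1}/\beta$. Put $t(\omega,\omega')=t_j$ if $\omega$ and $\omega'$ agree in exactly their first $j+1$ coordinates, and $t(\omega,\omega')=0$ if $\omega_1\ne\omega_1'$. Let $\vartheta(t)=t\xi'(t)-\xi(t)$. Take, all independent,

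- copies $\mathcal H^1,\mathcal H^2,\dots$ of $\mathcal H$;
- a Gaussian field $z(\omega)\in\mathbb R^N$ with i.i.d. coordinates of covariance $\xi'(t(\omega,\omega'))$;
- a scalar Gaussian field $y(\omega)$ of covariance $\vartheta(t(\omega,\omega'))$.

With $\mathsf p$ from the positivity principle, define
$$\varphi(s)=\frac1{\beta N}\mathbb E\log\sum_\omega\sum_{\sigma\in\Sigma}v_\omega\exp\Big(\beta\big[\sqrt s\,\mathcal H^{\omega_1}(\sigma)+\sqrt{sN}\,y(\omega)+\langle\sqrt{1-s}\,z(\omega)+y_0,\sigma\rangle\big]+\mathsf p(\sigma)\Big).$$
Let $\langle\cdot\rangle_s$ denote the average over two replicas, with normalized overlap $R$ and $t=t(\omega,\omega')$. Gaussian integration by parts gives
$$\varphi'(s)=-\frac\beta2\,\mathbb E\Big\langle1_{\omega_1=\omega_1'}\big(\xi(R)-\xi(t)-\xi'(t)(R-t)\big)\Big\rangle_s.$$
Since $\xi$ is convex on $[0,1]$, the bracket is at least $-C\varepsilon$ when $R\ge-\varepsilon$. The positivity principle, applied to the $\sigma$-marginal conditionally on all other randomness, gives $\varphi'\le C\beta\varepsilon$.

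Removing $\mathsf p$ changes $\varphi$ by $O(C_\varepsilon/N)$. The recursive formula for averages over a cascade [21, Theorem 2.9] and Lemma 9.1 then give
$$\varphi(1)\ge\frac1{\theta N}\log\mathbb Ee^{\theta W_\Sigma}+\mathcal R(\zeta)-o(1),\qquad\varphi(0)\le\mathcal P(\zeta)+\frac{\log(3/\delta)}\beta+o(1).$$
Let $N\to\infty$, $\varepsilon\to0$, $\beta\to\infty$ and $\delta\to0$, in this order.

### 9.3. The lower bound in (9.1)

We approximate the sphere by a product of small spheres, a device also used in [24], and we attach a label to each factor.

Fix $\beta\ge\max(2,\theta)$, $\delta=\beta^{-2}$ and $A>4\theta^2\xi'(1)$. Let $d$ be large and $Q=\lceil e^{Ad}\rceil$. Choose a $\delta\sqrt d$-net $\Sigma_d$ of the sphere $|\sigma|^2=d$ with at most $(3/\delta)^d$ points. By the continuity in $(\theta,b)$ noted above, we may take $N=nd$.

On configurations $(k_i,\sigma_i)_{i\le n}\in(\{1,\dots,Q\}\times\Sigma_d)^n$, let $\widehat{\mathcal H}$ be a centered Gaussian field with covariance
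$$N\xi\Big(\frac1N\sum_i1_{k_i=k_i'}\langle\sigma_i,\sigma_i'\rangle\Big),$$
and set
$$\widehat W=\max_{\mathbf k,\sigma}\Big\{\widehat{\mathcal H}(\mathbf k,\sigma)+\langle y_0,\sigma\rangle-\frac1\theta\sum_i\log k_i\Big\}.$$
For each $\mathbf k$, the field $\widehat{\mathcal H}(\mathbf k,\cdot)$ is a copy of $\mathcal H$ restricted to $\Sigma_d^n$. Therefore
$$e^{\theta\mathbb E\widehat W}\le\mathbb Ee^{\theta\widehat W}\le\Big(\sum_{k\le Q}\frac1k\Big)^n\,\mathbb Ee^{\theta W_N}.\tag{9.3}$$
The prefactor is $\exp(O(N\log d/d))$. So it suffices to bound the typical value of $\widehat W$ from below.

Apply (9.2) at inverse temperature $\beta$ to the spins $e_k\otimes\sigma/\sqrt d\in\mathbb R^{Qd}$, with the field and the label weights included in $\nu$. A maximum and a free energy differ by at most the entropy divided by $\beta$. Rescaling $\zeta$ by $\beta$, we get
$$\liminf_{n\to\infty}\frac{\mathbb E\widehat W}N\ge\inf_{0\le\zeta\le\beta}\Big\{\frac1d\mathsf S_\zeta\widehat F(0)-\mathcal R(\zeta)\Big\}-\frac{C\log\beta}\beta,\tag{9.4}$$
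where, for $y=(y_1,\dots,y_Q)\in(\mathbb R^d)^Q$,
$$\widehat F(y)=\max_{k\le Q}\Big\{(1-\delta)F(y_k+y_0)-\frac1\theta\log k\Big\}.$$
We claim that, uniformly in $\zeta$,
$$\mathsf S_\zeta\widehat F(0)\ge\mathsf S_{\zeta\vee\theta}[(1-\delta)F](y_0)-C\sqrt d.\tag{9.5}$$

Let $t_*$ be the first time at which $\zeta\ge\theta$, with $t_*=1$ if there is none. Let $F_*$ be the result of running the recursion for $(1-\delta)F$ from time $1$ down to time $t_*$. After $t_*$, we bound the recursion of a maximum below by the maximum of the recursions. Before $t_*$, we use Jensen's inequality. This gives
$$\mathsf S_\zeta\widehat F(0)\ge\mathbb E\max_{k\le Q}\Big\{\Phi_k-\frac1\theta\log k\Big\},$$
where the $\Phi_k$ are i.i.d. copies of $\Phi=F_*(y_0+\sqrt{\xi'(t_*)}\,g)$. On the other hand,
$$\mathsf S_{\zeta\vee\theta}[(1-\delta)F](y_0)=\frac1\theta\log\mathbb Ee^{\theta\Phi}.$$

To compare the two, subtract a constant so that $\mathbb E\Phi=0$. The variable $\Phi$ is an $l$-Lipschitz function of $g$, with $l^2=d\xi'(1)$. By Gaussian concentration, at least half of
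$$\mathbb Ee^{\theta\Phi}=\int_{\mathbb R}\theta e^{\theta a}\,\mathbb P(\Phi\ge a)\,da\ge1$$
comes from $a\in[-1/\theta,4\theta l^2]$. So for some $a$ in this interval, the probability $\rho=\mathbb P(\Phi\ge a)$ satisfies
$$e^{\theta a}\rho\ge\frac{\mathbb Ee^{\theta\Phi}}{Cd}.$$
By the choice of $A$, we have $\rho\ge1/Q$ for large $d$. With probability at least $1-1/e$, some $k\le\lceil1/\rho\rceil$ has $\Phi_k\ge a$. The median of the maximum is therefore at least
$$a-\frac1\theta\log\frac2\rho\ge\frac1\theta\log\mathbb Ee^{\theta\Phi}-C\log d.$$
The maximum is again an $l$-Lipschitz function of a Gaussian vector, so its mean and median differ by $O(\sqrt d)$. This proves (9.5).

Finally, $\mathcal R(\zeta)\le\mathcal R(\zeta\vee\theta)$. Combining (9.3)–(9.5) with Lemma 9.1 gives
$$\liminf_{N\to\infty}\frac1{\theta N}\log\mathbb Ee^{\theta W_N}\ge\inf_{\zeta\ge\theta}\{\mathcal P(\zeta)-\mathcal R(\zeta)\}-C\Big(\frac1{\sqrt d}+\frac\beta d+\frac{\log\beta}\beta\Big).$$
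Let $d\to\infty$ and then $\beta\to\infty$. This completes the proof of Theorem 2.4. ∎

## 10. Properties of the rate functions

### 10.1. Proof of Lemma 6.5

(a) Jensen's inequality and $\eta\ge\eta(q)$ show that the expression in (2.3) is at least
$$\frac{\xi'(q)}{2\eta(q)}+\frac12\theta^2(1-q)\eta(q)\ge\theta\sqrt{(1-q)\xi'(q)}.$$
The inequality $\eta(t)\ge\xi'(t)-\xi'(q)\ge\xi'(t-q)$ gives the second lower bound. For the upper bound, take $\zeta=1$ and
$$\eta(q)=4\bar\psi\,\xi'(1)+\frac1{\theta\sqrt{1-q}},$$
and use (5.1).

(b) By (2.5), $J$ vanishes on $(-\infty,E_0]$. Each $I_\pi$ is convex with $I_\pi(0)=0$, so $J(x)/x$ is nondecreasing.

Fix $x_1>E_0$. We show that for some $\varepsilon_0>0$, profiles with $q>1-\varepsilon_0$ may be ignored in $J(x)$ for all $0<x\le x_1$. By (a), the remaining profiles satisfy $\Psi_\pi\ge\frac12\xi(\varepsilon_0)\theta^2$. Their functions $I_\pi$ are then uniformly Lipschitz on $(-\infty,x_1]$, which proves (b).

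Let $1-q=\varepsilon<\varepsilon_0$. We may assume $I_\pi(x)\le A:=I^{\mathrm G}(x_1)+1$. With $C$ from (a), put
$$a=x-(A+2C)\sqrt\varepsilon.$$
For $\theta\le\varepsilon^{-1/2}$, part (a) gives
$$\theta a-f_\pi(\theta)\le\theta x-\Psi_\pi(\theta)-A\theta\sqrt\varepsilon.$$
The left side is thus nonpositive at $\theta=\varepsilon^{-1/2}$, and by concavity it stays nonpositive afterwards. Hence
$$f_\pi^*(a):=\sup_{\theta\ge0}\{\theta a-f_\pi(\theta)\}\le I_\pi(x).$$

Let $\pi'$ be obtained from $\pi$ by multiplying the amplitudes $z_k$ by $\rho=\sqrt{1-\varepsilon_1}$ and the masses by $\rho^2$. Each term of (2.2) is nondecreasing in $\theta$, so $f_{\pi'}(\theta)\ge f_\pi(\rho^P\theta)$. By (a), $\Gamma_{\pi'}(\theta)\ge c\theta\sqrt{\varepsilon_1}$. Therefore
$$I_{\pi'}(x)\le f_\pi^*\big(\rho^{-P}(x-c\sqrt{\varepsilon_1})\big).$$
Choose $\varepsilon_1$ small, and then $\varepsilon_0\le\varepsilon_1$ much smaller. The argument of $f_\pi^*$ is then at most $a$. So $I_{\pi'}(x)\le I_\pi(x)$, and $\pi'$ has mass at most $1-\varepsilon_0$.

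(c) Let $T>0$ exceed the Lipschitz constant of $J$ on $(-\infty,x]$. Recall that $\Psi_\pi$ is convex. If the supremum over $[0,T]$ is attained at some $\theta<T$, it equals $I_\pi(x)\ge J(x)$. Otherwise the left derivative $a$ of $\Psi_\pi$ at $T$ satisfies $a\le x$, and the supremum equals
$$I_\pi(a)+T(x-a)\ge J(a)+T(x-a)\ge J(x).\qquad∎$$

### 10.2. Proof of Lemma 6.6

Let $0<\theta\le T$, and let $\eta\in\mathcal K_0$ be nearly optimal for $\Psi^{\mathrm G}(\theta)$. Constants here may depend on $T$.

We first bound $\eta(0)$ from below. By (2.5), the function $\kappa=\theta\eta$ satisfies
$$\int_0^1\Big(\frac{\xi''}\kappa+\kappa\Big)\,dt\le C.$$
Since $\kappa$ is nondecreasing, $\kappa(\frac12)\le2C$. Since $\kappa$ is a convex function of $\xi'$, it follows that $\kappa\le\kappa(0)+C'\xi'$ on $[0,\frac12]$. Thus
$$C\ge\frac1{C'}\log\Big(1+\frac{C'\xi'(1/2)}{\kappa(0)}\Big),$$
and so $\theta\eta(0)\ge c_0$ for some $c_0>0$ depending only on $T$ and $\xi$.

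For $t\le q$ we have
$$\eta(0)+\xi'(t)\le\eta(t)\le\eta(q)-\xi'(q)+\xi'(t).$$
With $r=\xi'(q)/\eta(q)<1$, this gives
$$\frac12\int_0^q\Big(\frac{\xi''}\eta+\theta^2\eta\Big)dt\ge-\frac12\log(1-r)+\frac12\theta^2\xi(q)+\frac12c_0\theta q.$$
The restriction of $\eta$ to $[q,1]$ belongs to $\mathcal K_q$, and $f_\pi(\theta)\le\bar\psi\,\xi(q)\theta^2$. Up to an arbitrarily small error from the choice of $\eta$, we conclude that
$$\Psi_\pi(\theta)-\Psi^{\mathrm G}(\theta)\le\Big(\bar\psi-\frac12\Big)\xi(q)\theta^2+\Big[\log\mathbb Ee^{Y_\pi^2/(2\eta(q))}+\frac12\log(1-r)\Big]-\frac12c_0\theta q.$$

If $\pi$ has no hubs, then $Y_\pi$ is Gaussian and the bracket vanishes. This proves (b). If $\bar\psi=\frac12$, the bracket is nonpositive by (5.1).

In general $r\le C\theta q$. For small $r$ the bracket is $O(r^2)$, because $Y_\pi/\sqrt{\xi'(q)}$ has variance one and is uniformly sub-Gaussian. Since $\xi(q)\le\xi(1)q^2$, the right side is at most
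$$C(\theta q)^2-\tfrac12c_0\theta q$$
when $\theta q$ is small. This proves (a). ∎

## Appendix: Lipschitz bounds and Gaussian replacement

**Proof of Lemma 6.1.** Let $H_p$ be the symmetric $p$-linear form associated with the part of $H$ of degree $p$. The $X_\alpha$ with $|\alpha|=p$ are its coordinates in an orthonormal basis of symmetric tensors, up to the factor $\gamma_p/\sqrt N$. Hence for fixed unit vectors,
$$\mathbb P\big(|H_p(u^1,\dots,u^p)|>s\big)\le2e^{-cs^2N}.$$
The norm of $H_p$ is at most twice its maximum over a product of $1/(2p)$-nets, which has $e^{O(N)}$ points. The Lipschitz constant of $H$ on the unit ball is at most $\sum_pp\|H_p\|$. A union bound concludes the proof. ∎

**Proof of Lemma 6.2.** We use Lindeberg's method, as in [6], with relative errors in place of absolute ones. Write
$$\frac Nk\sum_i\widetilde H(v^i)=\sum_\alpha a_\alpha(\mathbf v)X_\alpha,\qquad\epsilon_\alpha=\max_{\mathbf v\in\mathcal T}|a_\alpha(\mathbf v)|.$$
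Suppose $\alpha$ has degree $j\ge2$ outside the support of $w$, and let $\alpha'$ be its restriction to that support. Then
$$\epsilon_\alpha\le CN^{(1-j)/2}(\log N)^P\,|w^{\alpha'}|.$$
Since $\sum_{|\alpha'|\le P}|w^{\alpha'}|^3\le P+1$, we get for large $N$
$$\max_\alpha\epsilon_\alpha\le N^{-0.4},\qquad\sum_\alpha\epsilon_\alpha^3\le N^{0.6}.$$

Let $\beta=N^{0.15}$, and define
$$\mathcal M_\beta=\frac1{\beta N}\log\sum_{\mathbf v\in\mathcal T}\exp\Big(\beta N\phi(\mathbf v)+\beta\sum_\alpha a_\alpha(\mathbf v)X_\alpha\Big),\qquad\Phi=N\chi(\mathcal M_\beta).$$
Then $\mathcal M_\beta-\mathcal M=o(1)$ deterministically. Also $|\partial_\alpha^j\Phi|\le C\beta^{j-1}\epsilon_\alpha^j$ for $j=1,2,3$.

Freeze all coefficients except $X_\alpha=y$, and put $F(y)=e^{\Phi}$. The bounds on the derivatives give
$$F(y)\ge F(0)e^{-C|y|},\qquad|F'''(y)|\le C\beta^2\epsilon_\alpha^3\,F(0)\,e^{C|y|}.$$
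The first two moments of $X_\alpha$ match those of a Gaussian. By Taylor's formula, replacing $X_\alpha$ by a Gaussian multiplies $\mathbb Ee^\Phi$ by $1+O(\beta^2\epsilon_\alpha^3)$. The total change in $\log\mathbb Ee^\Phi$ is therefore $O(N^{0.9})$.

For the statement on probabilities, take $\chi$ with values in $[-A,0]$, equal to $0$ on $F$ and to $-A$ outside $F^\delta$. ∎

## References

[1] A. Auffinger, G. Ben Arous and J. Černý. Random matrices and complexity of spin glasses. *Comm. Pure Appl. Math.* 66 (2013).

[2] F. Augeri. Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices. *Adv. Math.* 466 (2025).

[3] F. Augeri and A. Basak. Large deviations of the largest eigenvalue of supercritical sparse Wigner matrices. arXiv:2304.13364.

[4] F. Augeri, A. Guionnet and J. Husson. Large deviations for the largest eigenvalue of sub-Gaussian matrices. *Comm. Math. Phys.* 383 (2021).

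[5] G. Ben Arous, A. Dembo and A. Guionnet. Aging of spherical spin glasses. *Probab. Theory Related Fields* 120 (2001).

[6] S. Chatterjee. A generalization of the Lindeberg principle. *Ann. Probab.* 34 (2006).

[7] H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine and J.-C. Mourrat. One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368.

[8] H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with non-convex interactions. *Probab. Math. Phys.* 6 (2025).

[9] W.-K. Chen and A. Sen. Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. *Comm. Math. Phys.* 350 (2017).

[10] P. Contucci and E. Mingione. A multi-scale spin-glass mean-field model. *Comm. Math. Phys.* 368 (2019).

[11] N. A. Cook, R. Ducatez and A. Guionnet. Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

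[12] S. Dartois and B. McKenna. A moment-based approach to the injective norm of random tensors. arXiv:2603.01342.

[13] A. Dembo and O. Zeitouni. Matrix optimization under random external fields. *J. Stat. Phys.* 159 (2015).

[14] F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. *Comm. Math. Phys.* 233 (2003).

[15] A. Guionnet and J. Husson. Large deviations for the largest eigenvalue of Rademacher matrices. *Ann. Probab.* 48 (2020).

[16] B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

[17] A. Jagannath and I. Tobasco. Low temperature asymptotics of spherical mean field spin glasses. *Comm. Math. Phys.* 352 (2017).

[18] M. Kearns and L. Saul. Large deviation methods for approximate probabilistic inference. *Proc. 14th Conf. on Uncertainty in Artificial Intelligence* (1998).

[19] B. Lacroix-A-Chez-Toine, Y. V. Fyodorov and P. Le Doussal. Replica-symmetry breaking transitions in the large deviations of the ground-state of a spherical spin-glass. *J. Stat. Phys.* 191 (2024).

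[20] D. Panchenko. A note on Talagrand's positivity principle. *Electron. Commun. Probab.* 12 (2007).

[21] D. Panchenko. *The Sherrington–Kirkpatrick Model.* Springer, 2013.

[22] M. Sawhney and M. Sellke. Free energy universality of spherical spin glasses. arXiv:2408.13701.

[23] E. Subag. Free energy landscapes in spherical spin glasses. *Duke Math. J.* 173 (2024).

[24] E. Subag. Convergence of the free energy of spherical spin glasses. *J. Stat. Phys.* 189 (2022).

[25] M. Talagrand. Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. *J. Stat. Phys.* 126 (2007).
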